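\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{palatino}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RT}{{\mathbb{R}^3}}
\newcommand{\n}{\nabla}
\newcommand{\irt}{\int_{\RT}}
\newcommand{\HH}{H^1(\RT)}
\newcommand{\DD}{\mathcal{D}^{1,2}(\RT)}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{\bf Symmetry and uniqueness of the ground states for the nonlinear Schr\"odinger-Maxwell equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We deal with the ground states of the system
\[
\left\{
\begin{array}{ll}
-\Delta u+Vu+\phi u=|u|^{p-1}u & \hbox{in }\RT,\\
-\Delta\phi=u^2 & \hbox{in }\RT.
\end{array}
\right.
\]
For $3\le p<5$ and for every positive constant $V$, we show that they are radially symmetric, unique up to sign and translations, and nondegenerate. The cubic model is included, and the electrostatic repulsion may be arbitrarily strong. For $V=0$ the same method classifies the optimizers of the Coulomb-Sobolev inequality with exponent $p+1\in[4,6[$.
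\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the system
\begin{equation}\label{SM}\tag{$\mathcal{SM}$}
\left\{
\begin{array}{ll}
-\Delta u+Vu+\phi u=|u|^{p-1}u & \hbox{in }\RT,\\
-\Delta\phi=u^2 & \hbox{in }\RT,
\end{array}
\right.
\end{equation}
where $V\ge0$ is a constant and $2<p<5$. It describes a charged standing wave interacting with its own electric field, according to the model of Benci and Fortunato \cite{BF}. A coupling constant $\lambda>0$ in front of $\phi u$ can be removed by scaling, at the price of changing $V$. The only true parameter is $\lambda V^{-2(p-2)/(p-1)}$, so a small $V$ means a strong coupling.

For $V>0$, radial solutions were obtained by D'Aprile and Mugnai \cite{DM} when $3\le p<5$, and by Ruiz \cite{Ru} when $2<p<5$. Azzollini and Pomponio \cite{AP} proved that for $2<p<5$ there is a {\it ground state}, that is, a nontrivial solution in $\HH\times\DD$ whose action is minimal among all nontrivial solutions. They worked without symmetry because, as they pointed out, it was unknown whether the best radial solution is a ground state. For $V=0$ existence is due to Ianni and Ruiz \cite{IR}. In that setting the symmetry of the minimizers is listed as an open problem in \cite{BGMMV,MMV}, and their uniqueness in \cite{MMV}.

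The difficulty comes from the sign of the nonlocal term. Schwarz symmetrization and polarization increase the Coulomb energy, the system is not cooperative, and the reflection method of Lopes \cite{Lo} and Mari\c{s} \cite{Ma} leaves a remainder of the wrong sign. This is in contrast with the attractive case, for which we refer to \cite{Li} and to the recent papers \cite{FLZ,XZZ}. For repulsive interactions symmetry can really fail, as Ruiz \cite{Ru2} showed in large balls for some $p<2$. The positive results we know of are perturbative: Georgiev, Prinari and Visciglia \cite{GPV} proved that, for $1<p<2$, minimizers with small prescribed mass are radial, by comparing them with the ground state of the local equation \cite{K}. The analogous question for sets, in Gamow's liquid drop model, has been settled only recently \cite{CG}.

In the first part of the paper we take $V>0$. Our main result is the following.

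\begin{theorem}\label{main}
Let $p\in[3,5[$ and let $V$ be any positive constant. Then every ground state of \eqref{SM} is radially symmetric about some point.
\end{theorem}

In particular, for these exponents the best radial solution is a ground state. Once symmetry is available, ordinary differential equation techniques complete the picture.

\begin{theorem}\label{main2}
Let $p\in[3,5[$ and $V>0$. There is a positive radial function $U$ such that the ground states of \eqref{SM} are exactly the couples $(\pm U,\phi_U)$ and their translates. Moreover the kernel in $\HH$ of the linearized operator
\[
Lf=-\Delta f+(V+\phi_U-pU^{p-1})f+2U(-\Delta)^{-1}(Uf)
\]
is spanned by $\partial_1U,\partial_2U,\partial_3U$.
\end{theorem}

Let us describe the proof of Theorem \ref{main}. We put $\gamma=\frac34(p-1)$, take a positive ground state $u$, and place the origin at the center of mass of $u^{p+\gamma}$. Then we estimate the Dirichlet integral of $x_1u^\gamma$ from both sides.

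If $u$ is not even in $x_1$, the difference between $u$ and its reflection changes sign in the half-space $\{x_1>0\}$, and its two parts have comparable size. The sharp Sobolev inequality of $\R^5$, applied to each part, gives a lower bound which is almost twice the one valid for a single part. The gain of such a factor from a balancing condition is in the spirit of Aubin \cite{Au}.

The upper bound comes from the second variation. Coordinate functions are used there after centering, as in Frank and Lieb \cite{FL}, and powers of the solution as in Farina \cite{Fa}. For $p\ge3$ the electrostatic terms can be eliminated altogether, and only $\int u^{2\gamma}$ is left. To control this integral in the cubic case, the inequality $\int|u|^3\le\|\n u\|_2\|\n\phi_u\|_2$ of Lions \cite{L} is not accurate enough for our argument, and we improve its constant to $\sqrt{2/3}$. The two bounds then contradict each other.

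Theorems \ref{main} and \ref{main2} are the content of Section \ref{se:pos}.

The second part of the paper concerns the zero mass case $V=0$. On the space $E$ of the functions $u\in\DD$ with finite Coulomb energy, one has the Coulomb-Sobolev inequality
\begin{equation}\label{CS}
\irt|u|^{p+1}\le C\Big(\irt|\n u|^2\Big)^{\frac{5p-7}6}\Big(\irt\phi_uu^2\Big)^{\frac{5-p}6}.
\end{equation}
For $2<p<5$ its best constant is attained (\cite[Theorem 2.2]{BFV}, \cite[Theorem 2]{MMV}). Suitably rescaled, the optimizers solve \eqref{SM} with $V=0$, and they are its ground states in the sense of \cite{MMV}.

\begin{theorem}\label{main3}
Let $p\in[3,5[$. There is a positive radial function $U_0$ such that the optimizers of \eqref{CS} are exactly the functions $k\,U_0((x-x_0)/\ell)$, with $k\ne0$, $\ell>0$ and $x_0\in\RT$.
\end{theorem}

This is shown in Section \ref{se:zero}. We stress that our results do not cover the range $2<p<3$, where ground states also exist.

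\vspace{0.5cm}
\begin{center}{\bf NOTATION}\end{center}
\begin{itemize}
\item $\|\cdot\|_s$ is the norm of $L^s(\RT)$, and $\DD$ is the space of the functions in $L^6(\RT)$ with square integrable gradient;
\item $\phi_u=(4\pi|x|)^{-1}*u^2$, and
\[
T(u)=\irt|\n u|^2,\qquad M(u)=\irt u^2,
\]
\[
D(u)=\irt\phi_uu^2,\qquad N(u)=\irt|u|^{p+1};
\]
\item $u_\theta(x)=\theta^2u(\theta x)$ for $\theta>0$, and $w_\pm=\max\{\pm w,0\}$;
\item $H=\{x\in\RT\mid x_1>0\}$;
\item from now on $p\in[3,5[$, and
\[
\gamma=\frac{3(p-1)}4,\qquad
C_p=\frac{p\gamma}{p(2\gamma-1)-\gamma^2}=\frac{12p(p-1)}{(5p-9)(3p+1)}.
\]
\end{itemize}

\section{The positive mass case}\label{se:pos}

\subsection{Some preliminary results}

The solutions of \eqref{SM} are the couples $(u,\phi_u)$, where $u\in\HH$ is a critical point of
\[
I(u)=\frac12T(u)+\frac V2M(u)+\frac14D(u)-\frac1{p+1}N(u).
\]
We identify a solution with its first component. Every solution satisfies the Nehari and Pohozaev identities (see \cite{Ru})
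\begin{equation}\label{eq:NP}
T+VM+D=N,\qquad T+3VM+\frac52D=\frac6{p+1}N.
\end{equation}
For $v\ne0$ the function
\[
\theta\mapsto I(v_\theta)=\theta^3\Big(\frac12T(v)+\frac14D(v)\Big)+\theta\,\frac V2M(v)-\frac{\theta^{2p-1}}{p+1}N(v)
\]
has only one positive critical point, which is its maximum. By \cite[Lemmas 2.3, 2.4 and the proof of Theorem 1.1]{AP}, ground states exist and each of them satisfies
\begin{equation}\label{eq:c}
I(u)=\max_{\theta>0}I(u_\theta)\le\max_{\theta>0}I(v_\theta)\qquad\hbox{for all }v\in\HH\setminus\{0\}.
\end{equation}
As noted in \cite{AP}, a ground state has constant sign, and we always take it positive. By standard elliptic theory it is of class $C^2$ and decays exponentially, together with its gradient.

We begin with the improvement of Lions' inequality. The pointwise bound \eqref{eq:grad} is one of the sharp gradient estimates studied by Tkachev \cite{Tk}, and the function $P$ below is modeled on that of Weinberger \cite{We}. For a single set, \eqref{eq:tors} reduces to the inequality between Newtonian energy and torsional rigidity proved by Wang and Zhang \cite{WZ}; we need it for two nested sets.

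\begin{lemma}\label{le:lions}
For every $u\in\HH$ we have $\big(\irt|u|^3\big)^2\le\frac23\,T(u)D(u)$.
\end{lemma}

\begin{proof}
By density we may assume $u\in C_0^\infty(\RT)$ and $u\ge0$. For $s>0$ let $\Omega_s=\{u^2>s\}$. Denote by $h_s$ the Newtonian potential of the characteristic function of $\Omega_s$, and by $t_s\in H^1_0(\Omega_s)$ the solution of $-\Delta t_s=1$. For $x,a\in\RT$,
\[
a\cdot\n h_s(x)-h_s(x)=\int_{\Omega_s-x}\frac{a\cdot y-|y|^2}{4\pi|y|^3}\,dy
\le\frac1{4\pi}\int_{S^2}\int_0^\infty(a\cdot e-r)_+\,dr\,de=\frac{|a|^2}{12}.
\]
The choice $a=6\n h_s(x)$ gives
\begin{equation}\label{eq:grad}
3|\n h_s|^2\le h_s\quad\hbox{in }\RT.
\end{equation}
So $P=h_s-3|\n h_s|^2\in H^1_{\rm loc}(\RT)$ is nonnegative. In $\Omega_s$ it satisfies $-\Delta P=1+6|\n^2h_s|^2\ge3$, hence $P\ge3t_s$ there, by the weak maximum principle.

Let $s'>s$. Since $\int t_{s'}=\int|\n t_{s'}|^2=\int\n h_s\cdot\n t_{s'}$, we have $\int t_{s'}\le\int_{\Omega_{s'}}|\n h_s|^2$. Therefore
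\begin{equation}\label{eq:tors}
\int_{\Omega_{s'}}h_s\ge3\int_{\Omega_{s'}}(t_s+t_{s'}).
\end{equation}
By the layer cake formula for $u^2$,
\begin{align*}
D(u)&=2\iint_{0<s<s'}\Big(\int_{\Omega_{s'}}h_s\Big)ds\,ds'\\
&\ge6\int_0^\infty\!\!\int_{\Omega_s}\big[(u^2-s)t_s+s\,t_s\big]dx\,ds=6\int_0^\infty\!\!\int_{\Omega_s}u^2t_s\,dx\,ds.
\end{align*}
Now fix $\varepsilon>0$ and put $\zeta=\frac\varepsilon2\log(u^2/s)\in H^1_0(\Omega_s)$. Testing the equation of $t_s$ with $\zeta^2/(t_s+\delta)$ and letting $\delta\to0^+$, we find $\int_{\Omega_s}\zeta^2/t_s\le\int_{\Omega_s}|\n\zeta|^2$. Hence
\[
\int_{\Omega_s}u^2t_s\ge\int_{\Omega_s}\Big(2u\zeta-\frac{\zeta^2}{t_s}\Big)
\ge\int_{\Omega_s}\Big(\varepsilon u\log\frac{u^2}s-\varepsilon^2\frac{|\n u|^2}{u^2}\Big).
\]
Integration in $s$ yields $\frac16D(u)\ge\varepsilon\irt u^3-\varepsilon^2T(u)$, and it remains to optimize in $\varepsilon$.
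\end{proof}

The next lemma is the source of the lower bound. Its constant is
\[
\Sigma=\frac{15^{5/2}\pi^2}{128}>67.19.
\]

\begin{lemma}\label{le:half}
Let $Q\in L^\infty(H)$ be nonnegative, and let $w,\psi\in H^1_0(H)$ satisfy
\[
w\ne0,\qquad\int_H|\n w|^2\le\int_HQw^2,\qquad\psi\ge x_1Q^{3/4}.
\]
Then the numbers $P_\pm=\int_HQ\psi w_\pm$ are not both zero, and
\[
\int_H|\n\psi|^2\ge\Sigma\,\frac{(P_++P_-)^2}{P_+^2+P_-^2}.
\]
\end{lemma}

\begin{proof}
Given $\zeta\in C_0^\infty(H)$, we apply the Sobolev inequality of $\R^5$, whose best constant is $\frac{15}4\pi^{6/5}$ (see \cite{T}), to the function $(y,x_2,x_3)\mapsto\zeta(|y|,x_2,x_3)/|y|$, where $y\in\RT$. Since $\int_Hx_1^2|\n(\zeta/x_1)|^2=\int_H|\n\zeta|^2$, we get
\begin{equation}\label{eq:sob}
\int_H|\n\zeta|^2\ge\Sigma^{2/5}\Big(\int_Hx_1^{-4/3}|\zeta|^{10/3}\Big)^{3/5}.
\end{equation}
Consider the dual norm
\[
\|f\|_*=\sup\Big\{\int_Hf\zeta\;\Big|\;\zeta\in C_0^\infty(H),\ \int_H|\n\zeta|^2\le1\Big\}.
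\]
It comes from a scalar product whose kernel is the Dirichlet Green function of $H$. Thus two nonnegative functions have nonnegative scalar product.

Put $B_\pm=\int_HQw_\pm^2$ and $B=B_++B_->0$. We have
\[
x_1^{4/7}(Qw_\pm)^{10/7}=(Qw_\pm^2)^{3/7}(x_1Q^{7/4}w_\pm)^{4/7}\le(Qw_\pm^2)^{3/7}(Q\psi w_\pm)^{4/7},
\]
so \eqref{eq:sob} and H\"older's inequality give
\[
\|Qw_\pm\|_*^2\le\Sigma^{-2/5}\Big(\int_Hx_1^{4/7}(Qw_\pm)^{10/7}\Big)^{7/5}\le B_\pm^{3/5}\big(P_\pm^2/\Sigma\big)^{2/5}.
\]
Adding up and using H\"older's inequality for sums,
\[
\|Qw_+\|_*^2+\|Qw_-\|_*^2\le Bz^{2/5},\qquad\hbox{where }z=\frac{P_+^2+P_-^2}{\Sigma B}.
\]
On the other hand $B=\int_H(Qw)w\le\|Qw\|_*B^{1/2}$ by hypothesis, whence
\[
B\le\|Qw\|_*^2\le\|Qw_+\|_*^2+\|Qw_-\|_*^2.
\]
It follows that $z\ge1$, and so $2z^{2/5}\le2\sqrt z\le1+z$. By the parallelogram law,
\[
\big\|Q|w|\big\|_*^2=2\|Qw_+\|_*^2+2\|Qw_-\|_*^2-\|Qw\|_*^2\le B(2z^{2/5}-1)\le Bz.
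\]
We conclude because $(P_++P_-)^2\le\big\|Q|w|\big\|_*^2\int_H|\n\psi|^2$.
\end{proof}

We also need two elementary inequalities.

\begin{lemma}\label{le:means}
For $a,b>0$ let $Q=p\int_0^1(ta+(1-t)b)^{p-1}dt$ and $m=(a^\gamma+b^\gamma)/2$. Then
\begin{itemize}
\item[i)] $Q^{3/4}\le p^{3/4}m$;
\item[ii)] if $a\ne b$, we have $\displaystyle\frac32\le\frac{a^{p+\gamma}-b^{p+\gamma}}{Qm\,(a-b)}\le2$.
\end{itemize}
\end{lemma}

\begin{proof}
i) By homogeneity we may assume $a^{(p-1)/2}=1+d$ and $b^{(p-1)/2}=1-d$. Since $(p-1)/2\ge1$, convexity gives $Q/p\le\int_0^1(1+(2t-1)d)^2dt=1+d^2/3$. By the binomial series, $m=\frac12[(1+d)^{3/2}+(1-d)^{3/2}]\ge1+\frac38d^2$. So $Q/p\le m\le m^{4/3}$.

ii) We have $Q(a-b)=a^p-b^p$. Writing $a/b=e^{2s}$, the quotient equals $1+\tanh(\gamma s)/\tanh(ps)$. The claim follows from $\frac12\le\gamma/p\le1$, because $\tanh$ is odd, increasing, and concave on $[0,+\infty[$.
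\end{proof}

\subsection{The symmetry result}\label{se:sym}

Throughout this subsection $u$ is a positive ground state and $W=V+\phi_u$.

\begin{lemma}\label{le:second}
If $f\in\HH$ and $\irt u^pf=0$, then
\[
\irt|\n f|^2\ge p\irt(u^{p-1}-W)f^2.
\]
\end{lemma}

\begin{proof}
Let $\Psi(s,\theta)=I((u+sf)_\theta)$. At $(0,1)$ we have $\Psi_s=\Psi_\theta=0$. Using these two relations, the assumption on $f$ and $p\ge3$, at the same point we find
\[
\Psi_{s\theta}=-2V\irt uf,\qquad
-\Psi_{\theta\theta}=VM(u)+\frac{(2p-1)(2p-4)}{p+1}N(u)\ge\frac52N(u).
\]
By the implicit function theorem, the maximum point $\theta(s)$ of $\Psi(s,\cdot)$ is of class $C^1$ near $0$. By \eqref{eq:c}, the function $\Psi(s,\theta(s))$ has a minimum at $0$, so $\Psi_{ss}\ge\Psi_{s\theta}^2/\Psi_{\theta\theta}$. As $VM(u)\le N(u)$, this gives
\[
I''(u)[f,f]\ge-\frac{8V^2M(u)}{5N(u)}\irt f^2\ge-2V\irt f^2.
\]
On the other hand,
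\[
I''(u)[f,f]=\irt\Big(|\n f|^2+(W-pu^{p-1})f^2\Big)+2\irt\irt\frac{u(x)f(x)\,u(y)f(y)}{4\pi|x-y|}\,dx\,dy,
\]
and the double integral is at most $\irt\phi_uf^2$ by the Cauchy-Schwarz inequality. Hence $\irt|\n f|^2\ge\irt(pu^{p-1}-3W)f^2$, and we conclude since $3W\le pW$.
\end{proof}

\begin{lemma}\label{le:moment}
If $\irt x_1u^{p+\gamma}=0$, then $\irt|\n(x_1u^\gamma)|^2\le C_p\irt u^{2\gamma}$.
\end{lemma}

\begin{proof}
Let $f=x_1u^\gamma$. An integration by parts shows that $\irt|\n f|^2=\irt x_1^2|\n u^\gamma|^2$. Testing the equation with $x_1^2u^{2\gamma-1}$, we then obtain
\[
\irt(u^{p-1}-W)f^2=\frac{2\gamma-1}{\gamma^2}\irt|\n f|^2-\frac1\gamma\irt u^{2\gamma}.
\]
It suffices to insert this identity in Lemma \ref{le:second}.
\end{proof}

Our next goal is a bound for $\irt u^{2\gamma}$ which does not depend on $V$. Set
\[
\alpha=\frac{5-p}{2(p-1)}\in\Big]0,\frac12\Big],\qquad
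\beta=\frac{5-p}{2(p-2)}\in\,]0,1],\qquad
\rho=\frac{5p-7}{3(p+1)},
\]
and introduce the functionals
\[
R_1=\frac{T^{3/2}}{N^{1/2}}\Big(\frac MN\Big)^\alpha,\qquad
R_2=\frac{T^{3/2}}{N^{1/2}}\Big(\frac{\sqrt{2TD/3}}N\Big)^\beta.
\]
Both are invariant under dilations and under multiplication by constants. Since
\[
2\gamma=2\alpha+(p+1)(1-\alpha)=3\beta+(p+1)(1-\beta),
\]
H\"older's inequality and Lemma \ref{le:lions} imply
\begin{equation}\label{eq:R}
\irt u^{2\gamma}\le\Big(\frac{N(u)}{T(u)}\Big)^{3/2}R_i(u),\qquad i=1,2.
\end{equation}
We will compare $u$ with the function $v_0(x)=(1+|x|^2)^{-3/2}$.

\begin{lemma}\label{le:trial}
The numbers $g_i=\frac{C_p}{263}\big(\frac p\rho\big)^{3/2}R_i(v_0)$ satisfy
\[
\log g_1\le0.16\,\alpha,\qquad\log g_2\le-0.027.
\]
\end{lemma}

\begin{proof}
Direct computations give
\[
T_0:=T(v_0)=\frac{27\pi^2}{64},\qquad M_0:=M(v_0)=\frac{\pi^2}4,\qquad D(v_0)=\frac{5\pi^2}{128},
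\]
so that $L_0:=\sqrt{2T_0D(v_0)/3}=3\sqrt5\,\pi^2/64$. With the substitution $1+|x|^2=e^s$ and the inequality $e^s-1\ge se^{s/2}$, we also get
\[
N(v_0)=2\pi\int_0^\infty(e^s-1)^{1/2}e^{-(3p+1)s/2}ds\ge\nu:=\Big(\frac{4\pi}{6p+1}\Big)^{3/2}.
\]
Therefore $g_1\le b\,(M_0/\nu)^\alpha$ and $g_2\le b\,(L_0/\nu)^\beta$, where
\[
b=b(p)=\frac{C_p}{263}\Big(\frac p\rho\Big)^{3/2}T_0^{3/2}\nu^{-1/2}.
\]
We examine how each factor depends on $p$, denoting by a prime the derivative in $p$. We have $(-\log\nu)'\le9/19$, $\alpha\le-\alpha'$ and $\beta\le-\beta'$. Moreover $\log(M_0/\nu)\ge3/2$ and $\log(L_0/\nu)\ge3/5$. Hence
\begin{equation}\label{eq:mono}
\big(\alpha\log(M_0/\nu)\big)'\le\alpha'<0,\qquad\big(\beta\log(L_0/\nu)\big)'<0.
\end{equation}
The constant $C_p$ decreases, because $1/C_p=\frac54-\frac{7p+9}{12p(p-1)}$. The function $p/\rho$ is convex and equals $9/2$ at $p=3$ and at $p=7/2$. So it is at most $9/2$ on $[3,7/2]$, and increases afterwards. Finally, on $[3,7/2]$,
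\begin{align*}
C_p\Big(\frac{6p+1}{19}\Big)^{3/4}&\le C_p\,\frac{9p+11}{38}\\
&=\frac65\Big(1+\frac{(p-3)(45p^2-140p-57)}{19(5p-9)(3p+1)}\Big)\le1.002\,C_3,
\end{align*}
since the numerator in the last fraction is at most $17/8$ and the denominator is at least $1140$. Thus $b\le1.002\,b(3)$ on this interval, and $b(3)<0.50458$.

On the two remaining intervals we bound each monotone factor by its value at the appropriate endpoint. Together with \eqref{eq:mono}, this produces the following upper bounds:
\[
\begin{array}{c|c|c|c}
p & b & (M_0/\nu)^\alpha & (L_0/\nu)^\beta\\ \hline
{[3,7/2]} & 0.5056 & 2.142\,e^{\alpha-1/2} & 1.924\\
{[7/2,4]} & 0.577 & 1.688 & 1.549\\
{[4,5[} & 0.716 & 1.381 & 1.306
\end{array}
\]
In every row $g_2<0.973<e^{-0.027}$. In the last two rows $g_1<1$. In the first one $\log g_1\le0.08+\alpha-\frac12\le0.16\,\alpha$.
\end{proof}

\begin{lemma}\label{le:apriori}
We have $p^{3/2}C_p\irt u^{2\gamma}<263$.
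\end{lemma}

\begin{proof}
By \eqref{eq:NP} there is $\sigma\in[0,1[$ such that, for the function $u$,
\begin{equation}\label{eq:sigma}
2VM=\sigma\,\frac{5-p}{p+1}N,\qquad\frac32D=(1-\sigma)\frac{5-p}{p+1}N,\qquad\frac TN=\rho(1+\eta\sigma),
\end{equation}
where $\eta=\frac{5-p}{2(5p-7)}\le\frac18$. Since $p\ne5$, we can choose $v=k\,v_0(\cdot/\ell)$ with $T(v)=T(u)$ and $N(v)=N(u)$. Set
\[
\mu=\frac{M(v)}{M(u)},\qquad\xi=\frac{D(u)}{D(v)}.
\]
Assume that the lemma is false. Then \eqref{eq:R} gives
\[
(1+\eta\sigma)^{3/2}\le g_1\mu^{-\alpha},\qquad(1+\eta\sigma)^{3/2}\le g_2\,\xi^{\beta/2}.
\]
We have $\log(1+\eta\sigma)\ge\frac{15}{16}\eta\sigma$, $\eta/\alpha\ge\frac29$, $\eta/\beta\ge\frac18$ and $\beta\le1$. So Lemma \ref{le:trial} yields
\begin{equation}\label{eq:logs}
\log\mu\le0.16-0.31\,\sigma,\qquad\log\xi\ge0.054+0.35\,\sigma.
\end{equation}

Now we use the minimality of $u$. Let $\theta$ be the maximum point of $I(v_\theta)$. The equation $\frac d{d\theta}I(v_\theta)=0$ implies
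\[
\theta^{2p-4}\ge\frac{3(p+1)}{2(2p-1)}\,\frac{T(v)}{N(v)}\ge\frac{5p-7}{4p-2}\ge\frac45,
\]
and hence $\theta^2\ge4/5$. By \eqref{eq:c} we have $I(u_\theta)\le I(v_\theta)$, that is,
\[
\theta^2\big(D(u)-D(v)\big)\le2V\big(M(v)-M(u)\big).
\]
Since $\xi>1$, from \eqref{eq:sigma} we deduce
\begin{equation}\label{eq:comp}
0<\frac8{15}(1-\sigma)\Big(1-\frac1\xi\Big)\le\sigma(\mu-1).
\end{equation}
In particular $\mu>1$, so that $\sigma<0.52$ by \eqref{eq:logs}. As $e^s-1\le1.09\,s$ on $[0,0.16]$,
\[
\sigma(\mu-1)\le1.09\,\sigma(0.16-0.31\,\sigma)<0.023.
\]
As $1-e^{-s}\ge0.88\,s$ on $[0,0.24]$,
\begin{align*}
\frac8{15}(1-\sigma)\Big(1-\frac1\xi\Big)&\ge\frac8{15}\cdot0.88\,(1-\sigma)(0.054+0.35\,\sigma)\\
&\ge\frac8{15}\cdot0.88\cdot0.054>0.025.
\end{align*}
These two estimates contradict \eqref{eq:comp}.
\end{proof}

\subsubsection{Proof of Theorem \ref{main}}

After a translation, $\irt x\,u^{p+\gamma}\,dx=0$. This condition is preserved by rotations, so it is enough to prove that $u$ coincides with $\tilde u(x)=u(-x_1,x_2,x_3)$.

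Assume that $w=u-\tilde u$ is not identically zero, and define
\[
Q=p\int_0^1\big(tu+(1-t)\tilde u\big)^{p-1}dt,\qquad\psi=p^{3/4}x_1\,\frac{u^\gamma+\tilde u^\gamma}2.
\]
The functions $w$ and $\psi$ are odd in $x_1$, hence they belong to $H^1_0(H)$, while $Q$ is even and bounded. Subtracting the equations of $u$ and $\tilde u$, we get
\[
-\Delta w+\Big(V+\frac{\phi_u+\phi_{\tilde u}}2\Big)w+(\phi_u-\phi_{\tilde u})\frac{u+\tilde u}2=Qw.
\]
We multiply by $w$ and integrate. The last term on the left contributes
\[
\frac12\irt(\phi_u-\phi_{\tilde u})(u^2-\tilde u^2)=\frac12\|\n(\phi_u-\phi_{\tilde u})\|_2^2\ge0,
\]
so $\int_H|\n w|^2\le\int_HQw^2$. Moreover $\psi\ge x_1Q^{3/4}$ in $H$, by i) of Lemma \ref{le:means}. Thus Lemma \ref{le:half} applies.

Our choice of the origin means that $\int_Hx_1(u^{p+\gamma}-\tilde u^{p+\gamma})=0$. By ii) of Lemma \ref{le:means}, the integrand is $p^{-3/4}Q\psi w$ times a factor lying in $[3/2,2]$. Consequently $\frac34P_-\le P_+\le\frac43P_-$, and Lemma \ref{le:half} gives
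\[
\int_H|\n\psi|^2\ge\frac{49}{25}\,\Sigma>131.6.
\]
On the other hand, $\psi$ is the odd part of $p^{3/4}x_1u^\gamma$. By Lemmas \ref{le:moment} and \ref{le:apriori},
\begin{equation}\label{eq:upper}
\int_H|\n\psi|^2\le\frac{p^{3/2}}2\irt|\n(x_1u^\gamma)|^2<131.5.
\end{equation}
This contradiction proves the theorem.\qed

\subsection{The uniqueness result}\label{se:uniq}

Let $U$ be a positive radial solution of \eqref{SM}. We freeze the potential $W=V+\phi_U$ and study the local equation
\begin{equation}\label{eq:frozen}
-\Delta z+Wz=z^p\qquad\hbox{in }\RT.
\end{equation}
The proof of the next lemma follows the method of Shioji and Watanabe \cite{SW}. What has to be checked is a sign condition on $W$.

\begin{lemma}\label{le:frozen}
$U$ is the only positive radial solution of \eqref{eq:frozen} in $\HH$.
\end{lemma}

\begin{proof}
Write $r=|x|$ and set
\[
\kappa=\frac{2(p-1)}{p+3}\in\Big[\frac23,1\Big[,\qquad
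k_0=\frac{\kappa(1-\kappa)(2-\kappa)}2\in\Big]0,\frac4{27}\Big],
\]
\[
A(r)=r^2(2\kappa W+rW').
\]

\noindent{\sc Claim}: $A'(r)>0$ whenever $A(r)=k_0$.

Let $F=(r\phi_U)'=\int_r^\infty sU^2ds$. Since $\phi_U$ decreases, $F\le\phi_U\le W$. From $rW'=V+F-W$ we obtain
\[
A=r^2\big[(2\kappa-1)W+V+F\big],\qquad A'\ge r\big[4\kappa F-r^2U^2\big].
\]
If $A(r)=k_0$, then $r^2W(r)\le4/9$. So the positive function $y(s)=sU(s)$ satisfies $y''\le\frac4{9r^2}\,y$ for $s\ge r$, and the maximum principle gives $y(s)\ge y(r)e^{-2(s-r)/(3r)}$. Hence
\[
F(r)=\int_r^\infty\frac{y(s)^2}s\,ds\ge y(r)^2\int_0^\infty\frac{e^{-4t/3}}{1+t}\,dt\ge\frac37\,r^2U(r)^2.
\]
The claim follows from $4\kappa\ge8/3$.

\medskip
Given a positive radial solution $z\in\HH$ of \eqref{eq:frozen}, put $y=rz$ and
\[
J_z=r^\kappa\Big(y'^2-Wy^2+\frac2{p+1}z^{p-1}y^2\Big)-\kappa r^{\kappa-1}yy'+\frac{\kappa(\kappa-1)}2r^{\kappa-2}y^2.
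\]
Using $y''=(W-z^{p-1})y$ one finds $J_z'=r^{\kappa-3}(k_0-A)y^2$. The function $J_z$ tends to zero at the origin and, by the decay of $z$ and $z'$, at infinity. Since $A(0)=0$, the claim shows that $J_z$ first increases and then decreases. Thus $J_z>0$ on $]0,+\infty[$.

Suppose that $z_1,z_2$ are two different solutions, say with $z_2(0)>z_1(0)$. Let $y_i=rz_i$, $h=z_2/z_1$ and $X=h^2J_{z_1}-J_{z_2}$. Then $X(0^+)=0$ and
\[
X'=2hh'J_{z_1},\qquad(y_1^2h')'=y_1y_2\big(z_1^{p-1}-z_2^{p-1}\big).
\]
The second identity shows that $h'<0$ for small $r>0$, and that $h(r_0)<1$ if $r_0$ is the first positive zero of $h'$. At such a point we would have
\[
X(r_0)=\frac2{p+1}r_0^\kappa\,y_2^2\big(z_1^{p-1}-z_2^{p-1}\big)>0,
\]
although $X$ decreases on $]0,r_0[$. So $h'<0$ everywhere. Then $h$ is bounded and $X$ tends to zero at infinity, which is impossible because $X$ is strictly decreasing.
\end{proof}

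By the compactness of the radial embedding in $L^{p+1}(\RT)$, the quotient
\begin{equation}\label{eq:quot}
\frac{\irt\big(|\n z|^2+Wz^2\big)}{\|z\|_{p+1}^2}
\end{equation}
has a positive minimizer among the radial functions of $\HH$, and a multiple of it solves \eqref{eq:frozen}. By Lemma \ref{le:frozen}, $U$ is such a minimizer. In particular
\begin{equation}\label{eq:L0}
\irt\Big(|\n f|^2+(W-pU^{p-1})f^2\Big)\ge0\qquad\hbox{if $f$ is radial and }\irt U^pf=0.
\end{equation}

\subsubsection{Proof of Theorem \ref{main2}}

By Theorem \ref{main}, for the first statement it suffices to show that two positive radial solutions $U$ and $Z$ of \eqref{SM} coincide. With $W=V+\phi_U$, let
\begin{align*}
I_U(z)&=\frac12\irt\big(|\n z|^2+Wz^2\big)-\frac1{p+1}N(z)-\frac14D(U)\\
&=I(z)-\frac14\|\n(\phi_z-\phi_U)\|_2^2.
\end{align*}
Let $t_0>0$ be the maximum point of $t\mapsto I_U(tZ)$. Since $U$ minimizes \eqref{eq:quot}, we have $I_U(t_0Z)\ge I_U(U)=I(U)$. Since $p\ge3$, the function $t\mapsto I(tZ)$ has its only positive maximum point at $t=1$. Therefore
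\[
I(Z)\ge I(t_0Z)\ge I_U(t_0Z)\ge I(U).
\]
Exchanging $U$ and $Z$, we see that all these inequalities are equalities. So $t_0=1$ and $\phi_Z=\phi_U$, which means $Z=U$.

We turn to the kernel of $L$. As $L$ commutes with rotations, it is enough to consider elements of the form $f(r)Y$, where $Y$ is a spherical harmonic of degree $l$. The equation for $f$ depends only on $l$. Observe that the nonlocal part of $L$ is positive definite.

\medskip
\noindent{\sc Case 1:} $l=0$. We have $\langle LU,U\rangle=2D(U)-(p-1)N(U)<0$. If $f\ne0$ were a radial element of the kernel, $L$ would be nonpositive on the plane spanned by $U$ and $f$. This plane contains a function $g\ne0$ with $\irt U^pg=0$, and $\langle Lg,g\rangle>0$ by \eqref{eq:L0}, a contradiction.

\medskip
\noindent{\sc Case 2:} $l=1$. Here $f=U'$ is a solution. If there were a second independent one, some solution $f\ne0$ would satisfy $\irt U^pf(|x|)\,dx=0$. Normalizing $Y$ so that $Y^2$ has mean value one, \eqref{eq:L0} would give $0=\langle L(fY),fY\rangle\ge2\irt f^2/|x|^2>0$.

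\medskip
\noindent{\sc Case 3:} $l\ge2$. We may take $Y=r^{-l}\,{\rm Im}\,(x_2+ix_1)^l$, which is odd in $x_1$ and orthogonal to $x_1$ on the sphere. If $w=fY\ne0$ is in the kernel, Lemma \ref{le:half} applies with $Q=pU^{p-1}$ and $\psi=x_1Q^{3/4}$, and $P_+=P_-$. Hence $\int_H|\n\psi|^2\ge2\Sigma$, against \eqref{eq:upper}.\qed

\section{The zero mass case}\label{se:zero}

In this section $V=0$. We first check that the optimizers of \eqref{CS} have all the properties used in Section \ref{se:pos}.

\begin{lemma}\label{le:zero}
Up to a dilation and a constant factor, every optimizer $u$ of \eqref{CS} is a positive $C^2$ solution of \eqref{SM} which satisfies \eqref{eq:NP}, \eqref{eq:c} and
\begin{equation}\label{eq:decay}
u(x)+|\n u(x)|\le Ce^{-c\sqrt{|x|}}
\end{equation}
for some $C,c>0$.
\end{lemma}

\begin{proof}
Let $a=\frac{5p-7}6$ and $b=\frac{5-p}6$. Since $p\ne2$, we can rescale $u$ so that
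\[
\frac{T(u)}{2a}=\frac{D(u)}{4b}=\frac{N(u)}{p+1}.
\]
These relations are equivalent to \eqref{eq:NP}, and they turn the Euler-Lagrange equation of \eqref{CS} into \eqref{SM}. They also say that $I(u_\theta)$ is maximal at $\theta=1$. The number $\max_\theta I(v_\theta)$ is an increasing function of $\big(\frac12T(v)+\frac14D(v)\big)^{a+b}/N(v)$. By the inequality between weighted means, this quotient is bounded from below by a constant multiple of $T(v)^aD(v)^b/N(v)$, with equality for $v=u$. This proves \eqref{eq:c}.

The function $|u|$ is an optimizer too, so it solves \eqref{SM}. By subcritical regularity theory and the strong maximum principle, it is positive, of class $C^2$, and tends to zero at infinity. In particular $u$ has constant sign, and we may assume $u>0$. The function $\|u\|_\infty^{p-2}\phi_u-u$ is superharmonic, hence nonnegative. It follows that $u^{p-1}\le\frac12\phi_u$ for large $|x|$. As $\phi_u\ge c/(1+|x|)$, we get $\Delta u\ge c'u/|x|$ outside a ball. Comparison with $Ce^{-c\sqrt{|x|}}$, for a small $c$, and interior gradient estimates give \eqref{eq:decay}.
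\end{proof}

\subsection{Proof of Theorem \ref{main3}}

Let $u$ be an optimizer, normalized as in Lemma \ref{le:zero}. The arguments of Subsection \ref{se:sym} use only the equation, \eqref{eq:NP}, \eqref{eq:c} and the rapid decay of $u$. They remain valid for $V=0$, with $\sigma=0$ in Lemma \ref{le:apriori}. So $u$ is radial about some point.

Now let $U$ be a normalized optimizer, radial about the origin. The potential $W=\phi_U$ is comparable with $1/(1+|x|)$. Let $\mathcal X$ be the Hilbert space of the radial functions $z\in\DD$ with $\|z\|_{\mathcal X}^2=\irt(|\n z|^2+Wz^2)<\infty$. For $z\in\mathcal X$ and $r\ge1$,
\[
z(r)^2\le2r^{-3/2}\int_r^\infty s^{1/2}|z|\cdot s|z'|\,ds\le Cr^{-3/2}\|z\|_{\mathcal X}^2.
\]
Since $p\ge3$, we deduce that $|z|^{p-1}/W\to0$ at infinity, uniformly on the bounded sets of $\mathcal X$. Hence $\mathcal X$ is compactly embedded in $L^{p+1}(\RT)$, and \eqref{eq:quot} has a positive minimizer in $\mathcal X$. Moreover every positive solution of \eqref{eq:frozen} in $\mathcal X$ satisfies \eqref{eq:decay}, by the comparison used above.

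The proof of Lemma \ref{le:frozen} therefore applies, and shows that $U$ minimizes \eqref{eq:quot} in $\mathcal X$. By the first part of the proof of Theorem \ref{main2}, any two normalized optimizers which are radial about the origin coincide. We call this function $U_0$, and the theorem follows.\qed

\end{document}
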